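\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sph}{\mathbb S}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Four-manifolds with almost maximal $2$-systole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a universal constant $\delta>0$ with the following property. If a closed four-manifold has scalar curvature $\geq\sigma>0$ and homotopy $2$-systole larger than $(8\pi-\delta)/\sigma$, then its fundamental group is virtually a free product of surface groups and a free group. No topological hypothesis is needed. For torsion-free groups, the best constant in the $2$-systolic inequality is therefore infinite, equal to $8\pi$, or at most $8\pi-\delta$, and we determine which groups fall in each class. We also extend Xu's three-dimensional gap theorem to products with tori in dimensions up to seven.
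\end{abstract}
\maketitle

\section{Introduction}

For a closed Riemannian manifold $(M,g)$, put
\begin{equation}
\sys_{2,\pi}(M,g)=\inf\{\Area(\sph^2,f^*g): f\colon\sph^2\to M\text{ is not null-homotopic}\},
\end{equation}
with the value $\infty$ if $\pi_2(M)=0$. By a \emph{surface group} we mean the fundamental group of a closed surface $\Sigma$ with $\chi(\Sigma)\leq0$.

On $\sph^2\times\Sigma$, product metrics with a large second factor have $\sys_{2,\pi}\cdot\min\Sc$ arbitrarily close to $8\pi$. We ask which other four-manifolds come close to this value. Positive scalar curvature alone says nothing about the fundamental group in dimension four, since every finitely presented group occurs \cite{Carr}. Our main result shows that a large $2$-systole determines its structure.

\begin{theorem}\label{thm:main}
There is a universal constant $\delta>0$ such that the following holds. Let $(M^4,g)$ be a closed connected Riemannian manifold. Assume that
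\begin{itemize}
\item (scalar curvature) $\Sc(g)\geq\sigma>0$, and
\item (systole) $\sys_{2,\pi}(M,g)>(8\pi-\delta)/\sigma$.
\end{itemize}
Then a finite index subgroup of $\pi_1(M)$ is a free product of a free group and finitely many surface groups. If $\sys_{2,\pi}(M,g)>8\pi/\sigma$, then $\pi_1(M)$ is virtually free.
\end{theorem}

For torsion-free groups there is a converse. Let $\mathfrak s(\Gamma)$ be the supremum of $\sys_{2,\pi}(M,g)\cdot\min\Sc(g)$ over all closed four-manifolds with fundamental group $\Gamma$ and positive scalar curvature.

\begin{theorem}\label{thm:groups}
Let $\Gamma$ be a finitely presented torsion-free group.
\begin{enumerate}
\item If $\Gamma$ is free, then $\mathfrak s(\Gamma)=\infty$.
\item If $\Gamma$ is a free product of a (possibly trivial) free group and at least one surface group, then $\mathfrak s(\Gamma)=8\pi$.
\item In all other cases, $0<\mathfrak s(\Gamma)\leq8\pi-\delta$.
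\end{enumerate}
\end{theorem}

The constant $8\pi$ first appeared in the three-dimensional inequality of Bray--Brendle--Neves \cite{BBN}. The closest predecessor of Theorem \ref{thm:main} is due to Xu \cite{Xu}. He showed that $8\pi$ improves to about $5.44\pi$ for closed orientable three-manifolds that have $\pi_2\neq0$ and are not covered by $\sph^2\times\sph^1$. He--Li \cite{HeLi} construct three-dimensional metrics with large systole.

In higher dimensions, the bound $8\pi/\sigma$ was proved for manifolds modeled on a product: by Zhu \cite{Zhu} for $\sph^2\times\mathbb T^{n-2}$ with $n\leq7$, by Bi--Zhu \cite{BiZhu} in all dimensions, and by Wang--Xie \cite{WangXie} for $\sph^2\times P$ with $P$ a convex polygon, as conjectured by Gromov; see also \cite{Dihedral}. Stable $2$-systoles are treated in \cite{Stryker,CHZ}. The codimension two width theorem \cite{OpenAI} shows that the universal cover of a four-manifold of positive scalar curvature is two-dimensional at large scale. Theorem \ref{thm:main} says, roughly, that this two-dimensional space cannot branch when the systole is almost maximal. We know of no earlier gap below $8\pi$ for general Riemannian metrics in dimension greater than three.

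Our method also gives a gap for products.

\begin{theorem}\label{thm:product}
Let $Y_0$ be a closed oriented three-manifold finitely covered by a connected sum of at least two copies of $\sph^2\times\sph^1$. Let $3\leq n\leq7$, and let $M^n$ be a closed oriented manifold with a map of nonzero degree to $Y_0\times\mathbb T^{n-3}$. If $\Sc(g)\geq\sigma>0$, then
\[
\sys_{2,\pi}(M,g)\leq\frac{8\pi-\delta}{\sigma}.
\]
\end{theorem}

For $n=3$ this is Xu's theorem with a worse constant. Our $\delta$ comes from a compactness argument and is not explicit. We prove no analogue of Theorem \ref{thm:main} for arbitrary manifolds of dimension five or more.

Xu's proof uses the exponential growth of area under inverse mean curvature flow. A hypersurface in a four-manifold inherits only a weighted scalar curvature bound. The corresponding flow then controls weighted area, whereas the systole concerns ordinary area, and we do not see how to adapt that proof. Instead, we attach to each of three ends a positive solution of $\Delta_\rho G=k^2G$, and we minimize area with weights built from these solutions. Geometric means of positive solutions produce Hardy weights \cite{DFP}, a fact also used in spectral splitting theorems \cite{CMMR}. Here it yields a sharp lower bound for cuts between two ends, and we show that three such bounds are incompatible.

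To pass to four-manifolds, we slice a large $\mu$-bubble in the universal cover, following Gromov--Lawson \cite{GL83} and Chodosh--Li \cite{ChodoshLi}. We use the disk exchange of Meeks--Yau \cite{MeeksYau} and a Boolean algebra of cuts in the spirit of Dicks--Dunwoody \cite{DD}. Surface groups are recognized by a theorem of Bowditch \cite{Bowditch}.

Section \ref{sec:reduce} derives the three theorems from a statement about three-manifolds with three ends, Theorem \ref{thm:ends}. Section \ref{sec:ends} proves that statement.

\section{Reduction of Theorems \ref{thm:main}--\ref{thm:product} to three-manifolds with three ends}\label{sec:reduce}

A \emph{weight} is a smooth function $\rho>0$. We write
\[
\Delta_\rho f=\rho^{-1}\operatorname{div}(\rho\nabla f),\qquad
\Sc_\rho=\Sc-2\Delta\log\rho-|\nabla\log\rho|^2 .
\]
For a positive function $\Phi$,
\begin{equation}\label{eq:change}
\Sc_{\rho\Phi^2}=\Sc_\rho-4\Phi^{-1}\Delta_\rho\Phi .
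\end{equation}
Areas, distances and integrals are unweighted unless a weight is displayed. Homology has rational coefficients. The following theorem is proved in Section \ref{sec:ends}.

\begin{theorem}\label{thm:ends}
There is a universal constant $\eta\in(0,1)$ with the following property. Let $Y$ be a closed oriented three-manifold with a weight $\rho$ such that $\Sc_\rho\geq2$. Let $N$ be a connected regular cover of $Y$ with $H_1(N)=0$. Then for any three distinct ends of $N$, some embedded sphere of area less than $4\pi-3\eta$ separates two of them.
\end{theorem}

We take $\delta=2\eta$. After rescaling, the inequalities $\Sc\geq\sigma$ and $\sys_{2,\pi}>(8\pi-\delta)/\sigma$ give
\begin{equation}\label{eq:normal}
\min\Sc>2,\qquad \sys_{2,\pi}\geq4\pi-\eta .
\end{equation}

\subsection{Weighted $\mu$-bubbles}

We first recall the standard facts that we need; see \cite{SY,Gromov,ChodoshLi}.

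\begin{lemma}\label{lem:descent}
\begin{enumerate}
\item Let $S\subset X$ be a connected two-sided hypersurface that is a stable critical point of $\int_{\partial\Omega}\rho-\int_\Omega h\rho$. Then there is a function $u>0$ on $S$ with
\[
\Sc_{\rho u}(S)\geq\Sc_\rho(X)+h^2-2|\nabla h|+|\nabla\log u|^2 .
\]
\item A complete connected oriented surface $S$ with $\Sc_v\geq1$ is a sphere of diameter at most $2\pi$, and
\begin{equation}\label{eq:GB}
\int_S\bigl(\Sc_v+|\nabla\log v|^2\bigr)=8\pi .
\end{equation}
\item For every $\varepsilon>0$ there is $L>0$ with the following property. Let $X$ be complete and oriented, of dimension $3$ or $4$, with $\Sc_\rho\geq\sigma$. Then each ball $\overline B(x,r)$ lies in the interior of a compact connected smooth domain $\Omega\subset B(x,r+L)$ whose boundary has a weight $v$ with $\Sc_v\geq\sigma-\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
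(1) Put $V=\Sc_\rho(X)+h^2-2|\nabla h|$. The second variation formula and the Gauss equation give
\[
\int_S\rho\bigl(2|\nabla\varphi|^2+(\Sc_\rho(S)-V)\varphi^2\bigr)\geq0
\]
for compactly supported $\varphi$. Hence there is $u>0$ with $2\Delta_\rho u\leq(\Sc_\rho(S)-V)u$; see \cite{FCS} for noncompact $S$. Now use the identity $\Sc_{\rho u}=\Sc_\rho-2u^{-1}\Delta_\rho u+|\nabla\log u|^2$.

(2) Suppose that two points are more than $2\pi$ apart. Let $d$ be a suitably shifted and smoothed distance function with $|\nabla d|<1$, and minimize the functional in (1) with $h=-\tan(d/2)$ on the band $|d|<\pi$. This gives a closed curve with a weight $v'$ such that $\Sc_{v'}>0$. But $\int\Sc_{v'}\leq0$ on a closed curve. So $S$ is compact of diameter at most $2\pi$, and Gauss--Bonnet gives the rest.

(3) Minimize on a band of width comparable to $L$, with $h$ a rescaled tangent of a smoothed distance function, so that $h^2-2|\nabla h|\geq-\varepsilon$. Keep the component that contains the ball and apply (1).
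\end{proof}

If $N$ is oriented and $H_1(N)=0$, every closed connected oriented surface in $N$ separates. Consequently, if $\Omega\subset N$ is a compact connected domain, each component of $N\setminus\Omega$ is bounded by a single component of $\partial\Omega$.

\begin{lemma}\label{lem:line}
For every $\eta\in(0,1)$ there is $D>0$ such that the following hold in any complete connected oriented three-manifold $N$ with $\Sc_\rho\geq2$ and $H_1(N)=0$.
\begin{enumerate}
\item If $\gamma$ is a minimizing geodesic line, then each ball $B(\gamma(t),D)$ contains an embedded sphere of area less than $4\pi+\eta$ that separates the two ends of $\gamma$.
\item A connected set on which $\dist(o,\cdot)$ oscillates by at most $16$ has diameter at most $D$. Here $o\in N$ is any point.
\end{enumerate}
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:descent}(3), with $\varepsilon$ so small that the boundary components are spheres of area less than $4\pi+\eta$ and diameter at most $2\pi$.

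(1) Apply it to $\overline B(\gamma(t),2\pi)$. One boundary sphere separates $\gamma(t)$ from the forward end, so it meets the forward half of $\gamma$. By the diameter bound it misses the backward half. Hence it separates the two ends.

(2) Let $r$ be the distance from $o$ to the set. We may assume $r>L$. Apply the lemma to $\overline B(o,r-L)$. The set lies beyond a single boundary sphere $S$. A minimizing geodesic from $o$ to a point of the set crosses $S$, so that point is within $L+16$ of $S$.
\end{proof}

\subsection{Three-manifolds whose small spheres are inessential}\label{sec:three}

Let $Y$ be a closed connected oriented three-manifold with $\Sc_\rho\geq2$.

\subsubsection{First step: cutting $Y$ into pieces}

Choose a maximal family $\Sigma_1,\dots,\Sigma_r$ of disjoint, stable, $\rho$-weighted minimal spheres with connected complement. By Lemma \ref{lem:descent}, each has area at most $4\pi$ and diameter at most $2\pi$. Let $\widehat Y$ be $Y$ cut along them.

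Then $H_1(\widehat Y)=0$. Otherwise, since $\partial\widehat Y$ consists of spheres, some class of closed surfaces in $\widehat Y$ has nonzero intersection with a loop. We minimize weighted area in this class, with $\partial\widehat Y$ as a barrier. By the maximum principle and Lemma \ref{lem:descent}, the minimizer has an interior nonseparating spherical component. This contradicts maximality.

Let $N\to Y$ be the cover obtained by gluing copies of $\widehat Y$ along the Cayley tree of the free group $F$ of rank $r$. Then $H_1(N)=0$. The lifts of the $\Sigma_j$ span $H_2(N)$, and $H_2(N)\to H_2(Y)$ is onto.

\begin{lemma}\label{lem:pieces}
Finitely many disjoint closed oriented surfaces cut $Y$ into domains of diameter at most $D$.
\end{lemma}

\begin{proof}
Regard $\widehat Y$ as a subset of $N$. Choose a smooth function on $\widehat Y$ that is constant on each boundary sphere and differs from $\dist_N(o,\cdot)$ by at most $7$. Cut along the $\Sigma_j$ and along regular level sets of this function that avoid the boundary and are spaced at most $2$ apart. Now apply Lemma \ref{lem:line}(2).
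\end{proof}

\subsubsection{Second step: essential spheres come in tubes}

The next proposition says that the essential spheres of $Y$ are arranged along closed loops, with a constant homology class along each loop.

\begin{proposition}\label{prop:loops}
Let $A$ be a $\Q F$-module and $\mu\colon H_2(N)\to A$ an equivariant linear map. Assume that $\mu$ vanishes on every embedded sphere of area less than $4\pi-\eta$. Then there are finitely many loops $c_i$ in $Y$, representing elements $g_i\in F$, and nonzero elements $a_i\in A$ with $g_ia_i=a_i$, such that the following hold.
\begin{enumerate}
\item If $z\in H_2(N)$ has image $\bar z\in H_2(Y)$, then $\mu(z)=\sum_i(\bar z\cdot c_i)\,a_i$ in the coinvariants $A_F$.
\item For every point $x$ on the $g_i$-invariant lift of $c_i$, the ball $B(x,D+2\pi)$ contains a sphere $S$ with $\Area(S)<4\pi+\eta$ and $\mu(S)=a_i$.
\end{enumerate}
\end{proposition}

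\begin{proof}
Call an embedded sphere in $N$ \emph{small} if its area is less than $4\pi-3\eta$. Call it \emph{admissible} if its area is less than $4\pi+\eta$, and \emph{essential} if $\mu$ is nonzero on it.

Let $E$ be the space of ends of $N$. A clopen set $Z\subset E$ is the set of ends of a domain $\Omega$ with compact boundary, and we put $\mu(Z)=\mu([\partial\Omega])$. This is well defined and finitely additive, and $\mu(E)=0$. Each oriented sphere bounds a domain, and we call the set of ends of that domain its \emph{side}. Let $\mathcal B$ be the Boolean algebra generated by the sides of small spheres.

\smallskip
\emph{Surgery.} Let $\mathcal P$ be a finite disjoint family of small spheres, and let $S$ be admissible. We claim that there is a disjoint family $\mathcal P'\cup\mathcal S'$ such that:
\begin{itemize}
\item the members of $\mathcal P'$ are small, and each member of $\mathcal P$ is homologous to a sum of them;
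\item $S$ is homologous to the sum of the members of $\mathcal S'$, at most one of which is essential;
\item the members of $\mathcal S'$ are small if $S$ is small.
\end{itemize}

Start with $\mathcal S=\{S\}$, perturbed to be transverse to $\mathcal P$. Among the disks in either family bounded by an intersection circle, let $\mathsf D$ have least area. Its interior contains no intersection circle. Surger the sphere of the other family along $\mathsf D$. This keeps each family disjoint and reduces the number of circles.

By the choice of $\mathsf D$, neither new sphere has larger area than the old one, up to an arbitrarily small error. So smallness and admissibility are preserved. If $\mathsf D$ lies in a small sphere $P$, then $2\Area(\mathsf D)\leq\Area(P)$. The two new spheres then have total area less than
\[
(4\pi+\eta)+(4\pi-3\eta)=2(4\pi-\eta),
\]
so at most one of them is essential. In particular, an inessential sphere splits into two inessential spheres. Iterating proves the claim.

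By repeated use of the claim, every finite partition of $E$ into members of $\mathcal B$ is refined by the sets of ends of the complementary regions of a disjoint family of small spheres. Each such region has boundary on which $\mu$ vanishes. Therefore
\begin{equation}\label{eq:null}
\mu(C)=0\qquad\text{for all }C\in\mathcal B .
\end{equation}

\smallskip
\emph{A zero--one law.} Let $S$ be admissible with side $Z$, and let $E=C_1\sqcup\dots\sqcup C_m$ with $C_\alpha\in\mathcal B$. We claim that
\begin{equation}\label{eq:zeroone}
\mu(Z\cap C_\alpha)\neq0\quad\text{for at most one }\alpha .
\end{equation}
Choose $\mathcal P$ refining the partition and perform the surgery. Let $C$ be the set of ends of a complementary region $R$ of $\mathcal P'$, and let $Z'$ be the side of $S'\in\mathcal S'$.

If $S'\not\subset R$, then $Z'\cap C$ is empty or equal to $C$. If $S'\subset R$, then $Z'\setminus C\in\mathcal B$. The indicator function of $Z$ differs by a constant from the sum of those of the sets $Z'$. So \eqref{eq:null} gives $\mu(Z\cap C)=\sum_{S'\subset R}\mu(S')$. This is nonzero for at most one $R$, which proves \eqref{eq:zeroone}.

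\smallskip
\emph{Pairs of ends.} Now let $S$ be admissible and essential. By \eqref{eq:zeroone}, the sets $C\in\mathcal B$ with $\mu(Z\cap C)\neq0$ form an ultrafilter $\mathcal U$, and $\mu(Z\cap C)=\mu(S)$ for all of them. By \eqref{eq:null}, each of them meets both $Z$ and $E\setminus Z$. By compactness, so does their intersection.

No small sphere separates two points of this intersection. By Theorem \ref{thm:ends}, it therefore consists of exactly two ends $e\in Z$ and $e'\notin Z$. We call $\ell=(e,e')$ the \emph{essential pair} of $S$, and put $a_\ell=\mu(S)$. We identify $(e',e)$ with $-\ell$.

Let $Z'$ be any clopen set. By compactness, for all sufficiently small $C\in\mathcal U$ the set $Z'\cap C$ is $\emptyset$, $C$, $Z\cap C$ or $C\setminus Z$, according to which of $e,e'$ lie in $Z'$. Hence
\[
\mu(Z'\cap C)=\bigl(1_{Z'}(e)-1_{Z'}(e')\bigr)a_\ell .
\]
Apply this to the side of an admissible sphere $S'$ that separates $e$ from $e'$, and use \eqref{eq:zeroone}. We find that $S'$ is essential, that its pair is $\pm\ell$, and that $\mu(S')=\pm a_\ell$ with the same sign.

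Thus $a_\ell$ depends only on $\ell$, and an admissible sphere separates at most one essential pair. It follows that
\begin{equation}\label{eq:pairs}
\mu(z)=\sum_\ell(z\cdot\ell)\,a_\ell
\end{equation}
when $z$ is an admissible sphere. Here each pair is counted once, and $z\cdot\ell$ is the intersection number with a line from $e$ to $e'$. The lifts of the $\Sigma_j$ are admissible and span $H_2(N)$, so \eqref{eq:pairs} holds for all $z$.

\smallskip
\emph{Closing up.} The essential pairs determine an $F$-invariant family of edge-disjoint lines in the Cayley tree. The group $F$ acts freely on the tree with finitely many orbits of edges. So the family has finitely many orbits, and each line has an infinite cyclic stabilizer acting by translations. Choose representatives $\ell_i$, with generators $g_i$ of their stabilizers translating in the forward direction, and put $a_i=a_{\ell_i}$. Then $g_ia_i=a_i$.

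Let $\gamma$ be a minimizing line in $N$ joining the ends of $\ell_i$. Let $\Sigma$ be a lift of some $\Sigma_j$ that separates these ends. Follow $\gamma$ from a point $q\in\Sigma$ to $g_i\Sigma$, and continue to $g_iq$ along a path in $g_i\Sigma$ of length at most $2\pi$. Let $c_i$ be the projection of this path to $Y$. Then (1) follows from \eqref{eq:pairs}. Statement (2) follows from Lemma \ref{lem:line}(1), applied to the translates of $\gamma$ by powers of $g_i$.
\end{proof}

\subsection{Reduction of Theorem \ref{thm:main} to Theorem \ref{thm:ends}}

Let $M^4$ satisfy \eqref{eq:normal}. Write $\Gamma=\pi_1(M)$ and $A=H_2(\widetilde M)$.

\subsubsection{First step: finding an invariant sphere class}

\begin{proposition}\label{prop:fixed}
Let $H\leq\Gamma$ be a finitely generated one-ended subgroup. Then some finite index subgroup of $H$ fixes a nonzero element of $A$. If $\sys_{2,\pi}(M)>4\pi$, then $\Gamma$ has no such subgroup $H$.
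\end{proposition}

\begin{proof}
For $a\in A\setminus\{0\}$, let $X_a$ be the set of $x\in\widetilde M$ such that $a$ is represented by an integral cycle of mass at most $5\pi$ in $B(x,D+2\pi)$. Then $hX_a=X_{ha}$ for $h\in\Gamma$. By the deformation theorem for integral currents, a compact set meets only finitely many $X_a$.

We will also use the following consequence of cocompactness. For each $C_1$ there is $C_2$ such that a rational $2$-cycle in a ball of radius $C_1$ that bounds in $\widetilde M$ already bounds in the concentric ball of radius $C_2$. Indeed, a compact polyhedron has finite-dimensional homology, so the kernel of its map to $H_2(\widetilde M)$ dies in a larger compact set.

\smallskip
\emph{Decomposing a bubble.} Fix $x_0\in\widetilde M$. By Lemma \ref{lem:descent}(3), there are compact domains $\Omega$ containing arbitrarily large balls about $x_0$ such that $\partial\Omega$ has a weight with $\Sc_\rho\geq2$. Let $Y$ be a component of $\partial\Omega$. Apply Proposition \ref{prop:loops} to the map $H_2(N)\to H_2(Y)\to A$, with $F$ acting trivially on $A$. Its hypothesis holds by \eqref{eq:normal}. We obtain loops $c_i\subset Y\cap X_{a_i}$ such that each $2$-cycle $z$ in $Y$ has class $\sum_i(z\cdot c_i)a_i$ in $A$.

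We claim that there is a constant $C$, independent of $\Omega$ and $Y$, such that
\begin{equation}\label{eq:decomp}
Y=\sum_vZ_v+\sum_iT_i .
\end{equation}
Here the $Z_v$ and $T_i$ are rational $3$-cycles within distance $C$ of $Y$. Each $Z_v$ has diameter at most $C$, and $T_i$ lies within distance $C$ of $X_{a_i}$.

To see this, let $U_v$ be the domains and $F_e$ the surfaces of Lemma \ref{lem:pieces}. As chains, $\partial U_v=\sum_e\epsilon_{ve}F_e$ with $\sum_v\epsilon_{ve}=0$. Perturb the $c_i$ slightly to be transverse to the $F_e$. At each crossing $q$ of $c_i$, with sign $\epsilon_q$, choose a sphere $S_q$ of class $a_i$ near $q$, as in Proposition \ref{prop:loops}(2).

The cycle $F_e-\sum_{q\in F_e}\epsilon_qS_q$ bounds in $\widetilde M$. So it bounds a chain $W_e$ in a uniformly bounded neighborhood of $F_e$. Similarly, if $\alpha$ is an arc of $c_i$ between consecutive crossings $q$ and $q'$, then $S_{q'}-S_q$ bounds a chain $T_\alpha$ in a uniformly bounded neighborhood of $q$. The chains
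\[
Z_v=U_v-\sum_e\epsilon_{ve}W_e-\sum_{\alpha\subset U_v}T_\alpha,
\qquad T_i=\sum_{\alpha\subset c_i}T_\alpha
\]
are cycles and satisfy \eqref{eq:decomp}.

\smallskip
\emph{Paths that avoid $X_a$.} Map a Cayley graph of $H$ equivariantly to $\widetilde M$ by $h\mapsto hx_0$, with edges of length at most $\lambda$. This map is proper. Suppose that every nonzero element of $A$ has an infinite $H$-orbit.

Let $\mathcal G$ be the Schreier graph of the action of $H$ on $A\setminus\{0\}$. It is locally finite, and all its components are infinite. The set
\[
\mathcal F=\{b:\dist(x_0,X_b)\leq C+\lambda\}
\]
is finite, and so is the union of the finite components of $\mathcal G\setminus\mathcal F$. Hence there is $r_0$ such that every vertex of $\mathcal G$ is within distance $r_0$ of an infinite component of $\mathcal G\setminus\mathcal F$.

For a given $a$, the map $h\mapsto h^{-1}a$ sends the Cayley graph onto a component of $\mathcal G$. We lift an injective ray from an infinite component of $\mathcal G\setminus\mathcal F$. This gives a proper edge path that starts in the ball $B_H(r_0)$ and whose image stays at distance greater than $C$ from $X_a$.

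\smallskip
\emph{A degree.} Let $R>\lambda r_0$, and let $Z$ be a $3$-cycle outside $B(x_0,R)$. Define $\deg Z$ to be its intersection number with the image of a proper edge path starting in $B_H(r_0)$. This does not depend on the path. Indeed, the initial points of two paths can be joined inside $B(x_0,R)$. Since $H$ is one-ended, their tails can be joined away from $Z$. The resulting loop bounds in $\widetilde M$.

By the previous paragraph, $\deg Z=0$ if $Z$ lies within distance $C$ of some $X_a$.

If $R$ is large, we also have $\deg Z=0$ whenever $Z$ has diameter at most $C$. For the edges that meet $Z$, if there are any, lie in a ball $h_0B_H(r_1)$, where $r_1$ is independent of $Z$. Since $H$ is one-ended, there is $r_2$ such that every vertex outside $B_H(r_2)$ lies in the infinite component of the complement of $B_H(r_1)$. For large $R$ we have $|h_0|>r_2$. So some proper path from the identity misses $Z$.

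Now choose $\Omega\supset \overline B(x_0,R+C)$. Then $\deg\partial\Omega=\pm1$, so some component $Y$ has nonzero degree. This contradicts \eqref{eq:decomp}, and proves the first assertion.

If $\sys_{2,\pi}(M)>4\pi$, then all the $\Sigma_j$ are null-homologous in $\widetilde M$. So $\mu=0$, and there are no cycles $T_i$. The same contradiction then follows with $r_0=0$ and with no assumption on orbits.
\end{proof}

\subsubsection{Second step: recognizing surface groups}

We use the following theorem of Bowditch \cite{Bowditch}: if $H$ is of type $\mathrm{FP}_2$ over $\Q$ and $H^2(H;\Q H)$ contains a one-dimensional $H$-invariant subspace, then $H$ is virtually a surface group.

By Dunwoody's accessibility theorem \cite{Dunwoody}, $\Gamma$ is the fundamental group of a finite graph of groups with finite edge groups, whose vertex groups are finitely presented and are finite or one-ended. Let $H$ be a one-ended vertex group. By Proposition \ref{prop:fixed} and Poincar\'e duality, a finite index subgroup $H'\leq H$ preserves the orientation of $\widetilde M$ and fixes a nonzero class
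\[
\alpha\in H^2_c(\widetilde M;\Q)=H^2(M;\Q\Gamma).
\]
For $b\in H_2(\widetilde M)$ we have $\alpha(b)=\alpha(hb)$ for all $h\in H'$. This vanishes once $hb$ leaves the support of $\alpha$. So the exact sequence
\[
0\to H^2(\Gamma;\Q\Gamma)\to H^2(M;\Q\Gamma)\to\operatorname{Hom}_\Gamma(\pi_2(M),\Q\Gamma)
\]
shows that $\alpha\in H^2(\Gamma;\Q\Gamma)$.

Since the edge groups are finite, the Mayer--Vietoris sequence gives
\[
H^2(\Gamma;\Q\Gamma)=\bigoplus_vH^2(\Gamma_v;\Q\Gamma_v).
\]
Here $v$ runs over the vertices of the Bass--Serre tree, and $\Gamma$ permutes the summands accordingly. The support of $\alpha$ is a finite $H'$-invariant set of vertices. Every vertex other than the one fixed by $H$ has a finite stabilizer in $H$, hence an infinite $H'$-orbit. Therefore $\alpha\in H^2(H;\Q H)\cong H^2(H';\Q H')$. By Bowditch's theorem, $H$ is virtually a surface group.

Thus $\Gamma$ is a graph of finite groups and virtual surface groups over finite edge groups. Such a group is residually finite and has finitely many conjugacy classes of finite subgroups. So it has a torsion-free subgroup of finite index. This subgroup is a free product of a free group and finitely many torsion-free virtual surface groups, and the latter are surface groups \cite{EL}.

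If $\sys_{2,\pi}(M,g)>8\pi/\sigma$, we can rescale so that $\min\Sc>2$ and $\sys_{2,\pi}>4\pi$. Then all vertex groups are finite by Proposition \ref{prop:fixed}, and $\Gamma$ is virtually free. This proves Theorem \ref{thm:main}.

\subsection{Proofs of Theorems \ref{thm:groups} and \ref{thm:product}}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
If $\Gamma$ is torsion-free, the edge groups and the finite vertex groups above are trivial. The preceding proof then gives the upper bounds in (2) and (3). Positivity in (3) follows from \cite{Carr}. Statement (1) holds because $\sph^4$ and the connected sums of copies of $\sph^1\times\sph^3$ have $\pi_2=0$.

For the lower bound in (2), let $M$ be a connected sum of copies of $\sph^1\times\sph^3$ and of products $\sph^2\times\Sigma_i$, with $\pi_1(M)=\Gamma$. Take the unit metric on $\sph^2$ and large metrics on the $\Sigma_i$. The Gromov--Lawson construction \cite{GL80}, with thin necks, gives metrics with $\Sc\geq2-\varepsilon$.

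Each lift of a punctured $\sph^2\times\Sigma_i$ to $\widetilde M$ defines a $(1+\varepsilon)$-Lipschitz map $\widetilde M\to\sph^2$, by collapsing what lies beyond each neck to a point and projecting. A nonzero element of $\pi_2(M)$ has nonzero degree under one of these maps. Hence $\sys_{2,\pi}\geq4\pi/(1+\varepsilon)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Suppose that \eqref{eq:normal} holds. After passing to finite covers, $Y_0$ is a connected sum of at least two copies of $\sph^2\times\sph^1$. Minimize weighted area successively in the classes dual to the circle factors, using Lemma \ref{lem:descent}(1) with $h=0$ to choose each new weight. The minimizers are smooth because $n\leq7$. Keeping a suitable component at each stage, we obtain a closed connected $Y^3\subset M$ with $\Sc_\rho\geq2$ and a map $f\colon Y\to Y_0$ of nonzero degree.

Since $H_1(\widehat Y)=0$, the image of $\pi_1(\widehat Y)$ in the free group $\pi_1(Y_0)$ is trivial. So $f$ lifts to an equivariant map $N\to\widetilde Y_0$. Apply Proposition \ref{prop:loops} with $A=H_2(\widetilde Y_0)$.

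The module $A$ is the space of locally constant functions on the Cantor set of ends of $\widetilde Y_0$, modulo constants. A nontrivial element of $\pi_1(Y_0)$ acts on this Cantor set with north--south dynamics, so it fixes no nonzero element of $A$. Hence each $f(c_i)$ is null-homotopic.

Let $0\neq\beta\in H^1(Y_0)$, and let $z\in H_2(Y)$ be dual to $f^*\beta$. Then $z\cdot c_i=0$ for all $i$, so $f_*z=0$ by Proposition \ref{prop:loops}(1). But $f_*z$ is dual to $(\deg f)\beta\neq0$, a contradiction.
\end{proof}

\section{Minimal spheres weighted by positive solutions}\label{sec:ends}

This section is devoted to the proof of Theorem \ref{thm:ends}.

\subsection{First step: almost extremal spheres}

The following lemma lets us compare weighted and unweighted averages. The proof uses the conformal metric $v^2g$, which also plays a central role in \cite{XuSurfaces}.

\begin{lemma}\label{lem:round}
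For every $\varepsilon>0$ there is $\theta>0$ such that the following holds. Let $S$ be a Riemannian two-sphere with a weight $v$ such that $\Sc_v\geq2-\theta$ and $\Area(S)\geq4\pi-\theta$. If $\int_S|\nabla\xi|^2\leq\theta$, then there is a constant $b$ with
\[
\int_S|e^{\xi-b}-1|^2\leq\varepsilon .
\]
\end{lemma}

\begin{proof}
Consider a sequence of such data with $\theta_j\to0$. Write the metrics as $e^{2\omega_j}g_0$, where $g_0$ is the unit round metric, and let $dA_j$ be their area forms. Put $\zeta_j=\log v_j$. The measure
\[
\nu_j=\bigl(1-\Delta_0(\omega_j+\zeta_j)\bigr)dA_0
=\tfrac12\bigl(\Sc_{v_j}+|\nabla\zeta_j|^2\bigr)dA_j
\]
has mass $4\pi$. Therefore $\nu_j-dA_j\to0$ in total variation, and $\int|\nabla\zeta_j|^2\to0$.

After translating and dilating a stereographic coordinate $z$, we may assume that
\[
\sup_{z\in\mathbb C}\nu_j(B_1(z))=\nu_j(B_1(0))=1 .
\]
Pass to a subsequence so that $\nu_j$ converges weakly on the sphere to a measure $\nu$. Its atoms in $\mathbb C$ have mass at most $1$.

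Multiply $v_j$ by a constant so that $\zeta_j$ has $g_0$-mean zero. By Trudinger's inequality, $e^{\pm\zeta_j}\to1$ in every $L^q(g_0)$ with $q<\infty$. Write $\omega_j+\zeta_j=U_j+b_j$, where $U_j$ is the mean zero Green potential of $\nu_j$. Then $U_j$ converges in $L^1$ to the potential $U$ of $\nu$.

By the Brezis--Merle inequality \cite{BM}, $e^{2U_j}$ is bounded in $L^3$ near every point at which $\nu$ has mass at most $1$. Hence $e^{2U_j-2\zeta_j}\to e^{2U}$ in $L^2_{\rm loc}(\mathbb C)$. Since the $dA_j$-area of $B_1(0)$ tends to $1$, the constants $b_j$ converge to a finite limit $b_\infty$.

It follows that $e^{2(U+b_\infty)}g_0$ is a smooth metric of curvature $1$ on $\mathbb C$, with area measure $\nu|_{\mathbb C}$. By Chen--Li \cite{ChenLi}, a conformal metric on $\mathbb C$ with curvature $1$ and finite area has area $4\pi$. So $\nu$ has no atom at infinity, and $e^{2\omega_j}$ is bounded in $L^2(\sph^2,g_0)$.

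Finally, let $\bar\xi_j$ be the $g_0$-mean of $\xi_j$. By Trudinger's inequality, $e^{\xi_j-\bar\xi_j}\to1$ in $L^4(g_0)$. The lemma now follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Second step: three positive solutions}

Fix $k\in(0,1/2)$. Suppose that $N$ is as in Theorem \ref{thm:ends} and has three ends $e_1,e_2,e_3$ such that
\begin{equation}\label{eq:hyp}
\text{every embedded sphere separating two of them has area }\geq4\pi-k^3 .
\end{equation}
We will reach a contradiction when $k$ is less than a universal constant. Theorem \ref{thm:ends} then follows with $3\eta=k^3$.

Below, $c$ and $C$ are universal positive constants, and $o(1)$ tends to zero as $k\to0$, uniformly in $N$. Constants $C_N$ may depend on $N$ and $k$. The indices $i,j,l$ are a permutation of $1,2,3$. A \emph{cut from $e_i$ to $e_j$} is a smooth domain with compact boundary that contains the end $e_i$ but not $e_j$.

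\begin{lemma}\label{lem:G}
There are positive solutions $G_1,G_2,G_3$ of $\Delta_\rho G=k^2G$ on $N$ with the following properties, where $f_{ij}=\log(G_i/G_j)$.
\begin{enumerate}
\item $|\nabla\log G_i|\leq C_N$, and $G_i$ is of class $H^1$ outside any neighborhood of $e_i$.
\item For every cut $\Omega$ from $e_i$ to $e_j$, with outward normal $\nu$,
\begin{equation}\label{eq:flux}
\int_{\partial\Omega}\rho\,G_iG_j\,\partial_\nu f_{ij}=-1 .
\end{equation}
\item Along a minimizing line from $e_j$ to $e_i$, we have $G_i\to\infty$ as we approach $e_i$, while $G_iG_j$ and $G_iG_l$ stay bounded below by a positive constant.
\item $f_{ij}\to+\infty$ at the end $e_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the minimal Green's function of $-\Delta_\rho+k^2$ with respect to the weighted measure. Fix $o\in N$. Let $G_i$ be a subsequential limit of $\mathcal G(\cdot,y_m)/\mathcal G(o,y_m)$, where $y_m\to e_i$.

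Since $N$ covers a closed manifold, the Harnack inequality and the gradient estimate hold with uniform constants. On a domain with compact boundary that does not contain $e_i$, the energy of each approximating function equals a bounded boundary term. This gives (1). By completeness, Green's formula and the maximum principle hold for $H^1$ solutions on such domains.

The vector field $\rho(G_i\nabla G_j-G_j\nabla G_i)$ is divergence-free. By (1), its flux out of a domain that contains neither $e_i$ nor $e_j$ is zero. So its flux $\omega_{ij}=\omega_{ji}$ out of a cut $\Omega$ from $e_i$ to $e_j$ does not depend on the cut. Take $o\notin\overline\Omega$. Green's formula gives
\[
\omega_{ij}=\lim_mG_j(y_m)/\mathcal G(o,y_m).
\]
This is positive, since $G_j\geq C_N^{-1}\mathcal G(o,\cdot)$ on $\Omega$ by the maximum principle. Multiplying the three functions by positive constants, we arrange that $\omega_{12}=\omega_{13}=\omega_{23}=1$. This is (2).

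Let $\gamma$ be a line as in (3), and let $S_t$ be a sphere of area at most $5\pi$ near $\gamma(t)$, given by Lemma \ref{lem:line}(1). For large $t$ it separates $e_i$ from both other ends. By \eqref{eq:flux} and (1), the products $G_iG_j$ and $G_iG_l$ are at least $C_N^{-1}$ at $\gamma(t)$. Also $G_j(\gamma(t))\to0$ by (1). This gives (3).

It follows that $\min_{S_t}f_{ij}\to\infty$. For any constant $\Lambda$ and large $t\ll t'$, the maximum principle gives $G_i\geq\Lambda G_j$ between $S_t$ and $S_{t'}$. Letting $t'\to\infty$ proves (4).
\end{proof}

\subsection{Third step: lower bounds for cuts}

For a weight $w$, let $m_{ij}(w)$ be the infimum of $\int_{\partial\Omega}w$ over cuts from $e_i$ to $e_j$.

\begin{lemma}\label{lem:min}
Suppose that $\Sc_w\geq1$, that $|\nabla\log w|$ is bounded, and that $w\to\infty$ in both directions along a minimizing line $\gamma$ from $e_j$ to $e_i$. Then there is a stable $w$-weighted minimal sphere $S$ that separates $e_i$ from $e_j$ and satisfies $\int_Sw\leq m_{ij}(w)$.
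\end{lemma}

\begin{proof}
Take a minimizing sequence of cuts. A subsequence converges locally to a set $\Omega$ that locally minimizes weighted perimeter and has weighted perimeter at most $m_{ij}(w)$. By Lemma \ref{lem:descent}, each component of $\partial\Omega$ is a sphere.

Let $B_t$ be the ball of a small fixed radius about $\gamma(t)$. Since $w\to\infty$, the relative isoperimetric inequality gives $T$ such that no cut in the sequence fills exactly half of $B_t$ when $|t|\geq T$. By continuity in $t$, each cut fills more than half of $B_t$ for $t\geq T$, and less than half for $t\leq-T$.

The mean curvature of $\partial\Omega$ is bounded. So the monotonicity formula, together with $w\to\infty$, shows that $\partial\Omega$ misses $B_t$ for large $|t|$. Hence $\gamma$ starts outside $\Omega$ and ends inside it. Some component of $\partial\Omega$ has odd intersection number with $\gamma$, and we take it as $S$.
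\end{proof}

Define
\[
\Psi=\sum_{i=1}^3G_i^{2/3}G_j^{1/6}G_l^{1/6}.
\]

\begin{lemma}\label{lem:lower}
For small $k$ we have
\begin{align}
m_{ij}(\rho G_iG_j)&\geq\frac{1-o(1)}{2k}\qquad\text{for all }i\neq j,\label{eq:A}\\
m_{12}(\rho\Psi^2)&\geq\frac ck .\label{eq:B}
\end{align}
\end{lemma}

\begin{proof}
If $\alpha_1,\alpha_2,\alpha_3\geq0$ have sum $1$, then $\Phi=\prod G_s^{\alpha_s}$ satisfies
\begin{equation}\label{eq:hardy}
\Delta_\rho\Phi=\Bigl(k^2-\sum_{s<t}\alpha_s\alpha_t|\nabla f_{st}|^2\Bigr)\Phi .
\end{equation}

Suppose that $w$ satisfies the hypotheses of Lemma \ref{lem:min}, and that $\Sc_w\geq2-4k^2+Q$ with $Q\geq0$. Let $S$ be the resulting sphere. By Lemma \ref{lem:descent},
\[
(2-4k^2)\Area(S)+\int_S\bigl(Q+|\nabla^S\log u|^2+|\nabla^S\log(wu)|^2\bigr)\leq8\pi .
\]
Together with \eqref{eq:hyp}, this gives
\begin{equation}\label{eq:slack}
\begin{gathered}
\Area(S)=4\pi+o(1),\qquad\int_SQ\leq16\pi k^2(1+o(1)),\\
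\int_S|\nabla^S\log w|^2\leq Ck^2 .
\end{gathered}
\end{equation}
Lemma \ref{lem:round} applies to $S$ with the weight $v=wu$. So there is a constant $\bar w>0$ with $\|w/\bar w-1\|_{L^2(S)}=o(1)$.

\smallskip
\emph{Proof of \eqref{eq:A}.} For $\varepsilon>0$, put
\[
\Phi=\sqrt{G_iG_j}+\varepsilon(G_i+G_j),\qquad w=\rho\Phi^2,\qquad x=\sqrt{G_iG_j}/\Phi\leq1 .
\]
By \eqref{eq:change} and \eqref{eq:hardy}, we may take $Q=x|\nabla f_{ij}|^2$. The other hypotheses of Lemma \ref{lem:min} follow from Lemma \ref{lem:G}. By \eqref{eq:flux} and \eqref{eq:slack},
\[
1\leq\int_Swx^2|\nabla f_{ij}|
\leq\Bigl(\int_Sw^2\Bigr)^{1/2}\Bigl(\int_SQ\Bigr)^{1/2}
\leq(1+o(1))\,2k\int_Sw .
\]
Thus $m_{ij}(w)\geq(1-o(1))/(2k)$, uniformly in $\varepsilon$. Letting $\varepsilon\to0$ on each fixed cut gives \eqref{eq:A}.

\smallskip
\emph{Proof of \eqref{eq:B}.} Put $w=\rho\Psi^2$. By \eqref{eq:change} and \eqref{eq:hardy}, we may take $Q=\frac19\sum_{s<t}|\nabla f_{st}|^2$. Since
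\[
\Psi^2\geq G_i^{2/3}(G_iG_j)^{1/3}(G_iG_l)^{1/3},
\]
Lemma \ref{lem:G}(3) shows that $w\to\infty$ in both directions along a minimizing line from $e_2$ to $e_1$. The resulting sphere $S$ separates one end $e_i$ from both of the others.

The function $\log(G_iG_j/\Psi^2)$ is a Lipschitz function of the $f_{st}$, with a universal constant. By \eqref{eq:slack}, the restriction of $\log(\rho G_iG_j)$ to $S$ therefore has Dirichlet energy at most $Ck^2$. Lemma \ref{lem:round} gives constants $\bar w_j>0$, for both $j\neq i$, with
\[
\|\rho G_iG_j/\bar w_j-1\|_{L^2(S)}=o(1).
\]
By \eqref{eq:flux} and \eqref{eq:slack},
\[
1\leq\int_S\rho G_iG_j|\nabla f_{ij}|\leq Ck\,\bar w_j .
\]

Ordering the three values $G_1,G_2,G_3$ shows that, pointwise,
\[
\Psi^2\geq\Bigl(\max_sG_s\Bigr)\Bigl(\min_sG_s\Bigr)\geq\min_{j\neq i}G_iG_j .
\]
Evaluate this at a point of $S$ where $w/\bar w$ and both functions $\rho G_iG_j/\bar w_j$ are close to $1$. We obtain $\bar w\geq c/k$, and \eqref{eq:B} follows.
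\end{proof}

\subsection{Fourth step: a cut of small weight}

We now show that the three inequalities \eqref{eq:A} contradict \eqref{eq:B}.

Let $\chi\colon N\to[0,1]$ be locally Lipschitz, equal to $1$ on a neighborhood $U$ of $e_i$ with compact boundary, and equal to $0$ near $e_j$. If $w$ is integrable on $\{\chi>0\}\setminus U$, then
\begin{equation}\label{eq:coarea}
m_{ij}(w)\leq\int_Nw|\nabla\chi| .
\end{equation}
To see this, cut $\chi$ off at infinity outside $U$ and use the coarea formula.

\begin{lemma}\label{lem:rigid}
Put $p_{ij}=\log(G_iG_j)$. Then
\begin{equation}\label{eq:mass}
\int_{\{|f_{ij}|\leq1\}}\rho G_iG_j\leq\frac C{k^2},\qquad
\int_{\{|f_{ij}|\leq1\}}\rho G_iG_j|\nabla f_{ij}|^2\leq C .
\end{equation}
Moreover, for each fixed $L>0$,
\begin{equation}\label{eq:flat}
\int_{\{|f_{ij}|\leq L\}}\rho G_iG_j|\nabla p_{ij}|^2=o(1).
\end{equation}
\end{lemma}

\begin{proof}
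Write $f=f_{ij}$, $p=p_{ij}$ and $w=\rho e^p$. Let $\phi$ be a compactly supported Lipschitz function on $\R$. By Lemma \ref{lem:G}(4), the support of $\phi(f)$ avoids neighborhoods of $e_i$ and $e_j$. So Lemma \ref{lem:G}(1) justifies all the integrations by parts below.

Since $\operatorname{div}(w\nabla f)=0$, equation \eqref{eq:flux} gives
\begin{equation}\label{eq:energy}
\int_Nw\,\psi(f)|\nabla f|^2=\int_\R\psi
\end{equation}
for bounded, compactly supported $\psi$. This proves the second bound in \eqref{eq:mass}.

Apply \eqref{eq:coarea} to the composition of $f$ with a normalized primitive of $\phi^2$. This gives
\[
\int_N w\phi(f)^2|\nabla f|\geq m_{ij}(w)\int_\R\phi^2 .
\]
By Cauchy--Schwarz, \eqref{eq:energy} and \eqref{eq:A},
\begin{equation}\label{eq:vol}
4k^2\int_Nw\,\phi(f)^2\geq(1-o(1))\int_\R\phi^2 .
\end{equation}

On the other hand,
\[
2\Delta_\rho e^p=e^p\bigl(4k^2+|\nabla p|^2-|\nabla f|^2\bigr).
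\]
Multiply by $\rho\,\phi(f)^2$ and integrate. Using \eqref{eq:energy}, we get
\[
\int_Nw\,\phi(f)^2\bigl(4k^2+|\nabla p|^2\bigr)
=\int_\R\phi^2-4\int_Nw\,\phi(f)\phi'(f)\langle\nabla f,\nabla p\rangle .
\]
By Young's inequality and \eqref{eq:energy} again,
\begin{equation}\label{eq:upper}
4k^2\int_Nw\,\phi(f)^2+\frac12\int_Nw\,\phi(f)^2|\nabla p|^2
\leq\int_\R\phi^2+8\int_\R(\phi')^2 .
\end{equation}
A fixed choice of $\phi$ gives the first bound in \eqref{eq:mass}.

Now let $\phi$ equal $1$ on $[-L,L]$ and decay linearly to zero over intervals of length $T$. Subtracting \eqref{eq:vol} from \eqref{eq:upper} bounds the integral in \eqref{eq:flat} by $o(1)(L+T)+32/T$. Let $k\to0$, and then $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ends}]
Let $\chi$ be the truncation of $\min(f_{12},f_{13})$ to the interval $[0,1]$. By Lemma \ref{lem:G}(4), it equals $1$ near $e_1$ and vanishes near $e_2$ and $e_3$. Since $\Psi\leq3\max_sG_s$, Lemma \ref{lem:G}(1) shows that \eqref{eq:coarea} applies with $w=\rho\Psi^2$. Therefore
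\[
m_{12}(\rho\Psi^2)\leq\sum_{j=2,3}\int_{R_j}\rho\Psi^2|\nabla f_{1j}|,
\qquad R_j=\{0\leq f_{1j}\leq1,\ f_{1j}\leq f_{1l}\},
\]
where $\{j,l\}=\{2,3\}$. By symmetry it suffices to estimate the term with $j=2$. On $R_2$ we have $G_3\leq G_2\leq G_1\leq eG_2$, and hence
\[
\Psi^2\leq Ce^{-f_{23}/3}\,G_1G_2,\qquad f_{23}\geq0 .
\]

Fix $L>0$. By \eqref{eq:mass} and Cauchy--Schwarz, the part of $R_2$ where $f_{23}\geq L$ contributes at most $Ce^{-L/3}/k$.

On the remaining part $R_2'$, we have $|f_{13}|\leq L+1$ and $|f_{23}|\leq L$. The product $G_1G_2$ is at most $e^{L+1}G_1G_3$ and at most $e^{L+1}G_2G_3$. Since $f_{12}=p_{13}-p_{23}$, estimate \eqref{eq:flat} for the pairs $(1,3)$ and $(2,3)$ gives
\[
\int_{R_2'}\rho G_1G_2|\nabla f_{12}|^2=o(1).
\]
By \eqref{eq:mass} and Cauchy--Schwarz, $R_2'$ contributes $o(1)/k$.

Altogether, for each fixed $L$,
\[
k\,m_{12}(\rho\Psi^2)\leq Ce^{-L/3}+o(1).
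\]
Choose $L$ large and then $k$ small. Both choices are universal, and the resulting inequality contradicts \eqref{eq:B}. Hence \eqref{eq:hyp} cannot hold, and Theorem \ref{thm:ends} follows.
\end{proof}

\end{document}
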